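\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hk}{\mathsf{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}
\title[Logarithmic decay for BV coefficients]{Optimal logarithmic time-decay for a two dimensional wave equation with coefficients of bounded variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
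We study the wave equation in the plane with two scalar coefficients which are bounded above and below, constant outside a disc, and of bounded variation (BV). With no assumption on trapping or on the geometry of the discontinuities, we show that the local energy decays at the same optimal logarithmic rate as for smooth coefficients. This follows from an exponential bound on the cutoff resolvent, which also holds for semiclassical Schr\"odinger operators with BV potentials. The proof uses a Carleman weight solving a nonlinear elliptic equation built from the solution. We control the weight by applying the Gauss--Bonnet theorem to its level curves.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

We determine the worst possible rate of local energy decay for the two dimensional problem
\begin{equation}\label{wave}
\begin{cases}
\beta(x)\partial_t^2 w-\dv(\alpha(x)\nabla w)=0, \qquad (x,t)\in\R^2\times(0,\infty),\\
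w(\cdot,0)=w_0,\quad \partial_t w(\cdot,0)=w_1,\\
\supp w_0,\ \supp w_1\subseteq B(R),
\end{cases}
\end{equation}
when the coefficients have bounded variation. Here $B(R)$ is the open disc of radius $R$ about the origin. Writing $\Var f$ for the total mass of the distributional gradient of $f$, we assume that $\alpha,\beta\in L^\infty(\R^2)$ are real and satisfy
\begin{equation}\label{hyp1}
\inf\alpha,\ \inf\beta>0,\qquad \Var\alpha+\Var\beta<\infty,
\end{equation}
and that, for some $R_0>0$,
\begin{equation}\label{hyp2}
\alpha(x)=\beta(x)=1,\qquad |x|\ge R_0 .
\end{equation}
Other positive constant values at infinity are reduced to these by scaling.

Let $\mathcal H=L^2(\R^2;\beta\,dx)$. The closed form $\int\alpha|\nabla u|^2dx$, with domain $H^1(\R^2)$, defines a nonnegative self-adjoint operator $H=-\beta^{-1}\dv\alpha\nabla$ on $\mathcal H$. The solution of \eqref{wave} is
\begin{equation}\label{soln}
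w(t)=\cos(tH^{1/2})w_0+\frac{\sin(tH^{1/2})}{H^{1/2}}w_1 .
\end{equation}

\begin{theorem}\label{thm:decay}
Assume \eqref{hyp1} and \eqref{hyp2}, and fix $s,R,R_1>0$. There is $C>0$ such that, for all $w_0\in\mathcal D(H^{(s+1)/2})$ and $w_1\in\mathcal D(H^{s/2})$ supported in $B(R)$, and all $t>0$,
\begin{equation}\label{decay}
\|w(t)\|_{H^1(B(R_1))}+\|\partial_tw(t)\|_{L^2(B(R_1))}
\le C\,\frac{\|(1+H)^{\frac{s+1}2}w_0\|_{\mathcal H}+\|(1+H)^{\frac s2}w_1\|_{\mathcal H}}{(\log(2+t))^{s}} .
\end{equation}
\end{theorem}

The theorem covers every medium made of finitely many homogeneous pieces of finite perimeter. The interfaces may have corners, cusps and junctions, they may have infinitely many components, and the contrasts are arbitrary. The rate cannot be improved, even for a single circular inclusion. This phenomenon goes back to Ralston \cite{ra}, and we recall an example at the end of Section \ref{s:decay}.

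Our starting point is the work of Datchev and Shapiro \cite{ds}, who showed that in one dimension BV coefficients give exponential decay. In higher dimensions rays can be trapped, and the benchmark is the logarithmic decay proved by Burq \cite{bu} for smooth coefficients. Bellassoued \cite{be} extended Burq's theorem to a jump across a smooth interface. For $\alpha\equiv1$, Shapiro \cite{sh18} treated Lipschitz $\beta$, and Jayasinghe, Morgan, Shapiro and Yang \cite{jmsy} allowed jumps on spheres, with radial variation controlled uniformly in the angle. For $\alpha\equiv1$ and bounded $\beta$, Carleman estimates give the slower rate $(\log\log t/\log t)^{3/4}$; see \cite{kv,sh20,vo20}. Rough coefficients obeying a monotonicity condition, which excludes trapping, are treated in \cite{gps,ms}. We know of no earlier decay rate in the plane for general BV coefficient $\alpha$.

Theorem \ref{thm:decay} is a consequence of a resolvent estimate. The operator $H$ fits the black box framework of \cite{sz} and \cite[Chapter 4]{dz}. Thus, for $\chi\in C_0^\infty(\R^2)$, the family
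\[
R_\chi(\lambda)=\chi R(\lambda)\chi=\chi(H-\lambda^2)^{-1}\chi:\mathcal H\to\mathcal H
\]
extends meromorphically from the first quadrant to $\real\lambda>0$.

\begin{theorem}\label{thm:res}
Assume \eqref{hyp1} and \eqref{hyp2}, and let $\chi\in C_0^\infty(\R^2)$. There is $C>0$ such that $R_\chi$ has no poles in the region $\real\lambda\ge1$, $|\imag\lambda|\le e^{-C\real\lambda}$, and in this region
\begin{equation}\label{res}
\|R_\chi(\lambda)\|_{\mathcal H\to\mathcal H}\le e^{C\real\lambda}.
\end{equation}
\end{theorem}

The same proof gives the semiclassical version, which was known for Lipschitz potentials when $\alpha\equiv1$ \cite{sh19}.

\begin{theorem}\label{thm:sc}
Let $\alpha$ be as above, and let $V\in L^\infty(\R^2)$ be real and compactly supported, with $\Var V<\infty$. Fix $[E_{\min},E_{\max}]\subseteq(0,\infty)$ and $\chi\in C_0^\infty(\R^2)$. There are $C,h_0>0$ such that
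\[
\|\chi(-h^2\dv\alpha\nabla+V-E-i0)^{-1}\chi\|_{L^2\to L^2}\le e^{C/h},\qquad E\in[E_{\min},E_{\max}],\ 0<h\le h_0 .
\]
\end{theorem}

Behind all three results is Theorem \ref{thm:int} below. It says that a solution of $\dv(\alpha\nabla u)+\lambda^2bu=0$, with $\alpha$ and $b$ of bounded variation, exceeds its size on a surrounding annulus by a factor of at most $e^{C\lambda}$. The closest earlier estimates are those of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{lmnn} on the Landis conjecture. They treat $\alpha\equiv1$ and bounded real $b$, with $\lambda\sqrt{\log\lambda}$ in place of $\lambda$; Campagne \cite{ca} allows Lipschitz $\alpha$. Kukavica and Xu \cite{kx} recently constructed a real solution of $\Delta u=Vu$ on $\R^2$, with $|V|\le1$, which decays like $\exp(-c|x|\sqrt{\log|x|})$. Rescaling it shows that Theorem \ref{thm:int} is false if $b$ is only assumed bounded.

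Section \ref{s:review} collects standard tools. Theorem \ref{thm:int} is proved in Section \ref{s:int}, after a change of variables which is carried out in Appendix \ref{s:app}. We deduce Theorems \ref{thm:res} and \ref{thm:sc} in Section \ref{s:res}, using a resolvent identity of Vodev \cite{vo14}. Section \ref{s:decay} derives Theorem \ref{thm:decay} from Stone's formula, in the manner of \cite{cv,sh18}.

The proof of Theorem \ref{thm:int} uses in an essential way that the dimension is two and that the coefficients are real and scalar. We make no claim about higher dimensions or about matrix coefficients.

\section{Review of BV and of quasiconformal maps}\label{s:review}

We identify $\R^2$ with $\C$ and write $2\partial=\partial_1-i\partial_2$ and $2\dbar=\partial_1+i\partial_2$. For vectors, $X^\perp=(-X_2,X_1)$, $X\wedge Y=X_1Y_2-X_2Y_1$, and $\curl X=\partial_1X_2-\partial_2X_1$. The $L^s(\R^2)$ norm is $\|\cdot\|_s$.

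Let $f_\lambda$ denote the convolution of $f$ with a fixed nonnegative smooth mollifier, supported at scale $1/\lambda$.

\begin{proposition}[mollification]\label{p:moll}
If $f\in L^\infty(\R^2)$ and $\Var f<\infty$, then $|f_\lambda|+\lambda^{-1}|\nabla f_\lambda|\le C\|f\|_\infty$, $\|\nabla f_\lambda\|_1\le\Var f$, and
\begin{equation}\label{moll}
\|f-f_\lambda\|_2^2+\lambda^{-2}\|\nabla f_\lambda\|_2^2\le C\lambda^{-1}\|f\|_\infty\Var f .
\end{equation}
\end{proposition}

Indeed, $\|f-f_\lambda\|_1\le C\lambda^{-1}\Var f$, and \eqref{moll} follows by multiplying the $L^1$ and $L^\infty$ bounds. The next two propositions can be found in \cite[Chapters 3--5 and 16]{aim}.

\begin{proposition}[Cauchy transform]\label{p:cauchy}
Let $2<p<\infty$, and let $f\in L^p$ be supported in a disc of radius $\rho$. Then $\mathcal Cf=(\pi z)^{-1}*f$ is H\"older continuous, $\dbar\mathcal Cf=f$, and
\[
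\|\mathcal Cf\|_\infty\le C_p\rho^{1-2/p}\|f\|_p,\qquad \|\nabla\mathcal Cf\|_s\le C_s\|f\|_s,\quad 1<s\le p .
\]
\end{proposition}

A quasiconformal map $g$ of the plane is \emph{principal} if it is conformal near infinity and $g(z)=z+O(1/z)$ there. In that case $g(z)-z=\mathcal C(\dbar g)$. We write $J_g$ for the Jacobian and $\mu_g=\dbar g/\partial g$.

\begin{proposition}[isothermal coordinates]\label{p:qc}
Let $\mathsf A$ be a measurable symmetric matrix with determinant one and eigenvalues in $[K^{-1},K]$, equal to $I$ outside a compact set. There is a principal $K$-quasiconformal map $g$ with $Dg\,\mathsf A\,Dg^T=J_gI$ and $|\mu_g|\le|\mathsf A-I|$.

There is $q=q(K)\in(1,2)$ such that every principal $K$-quasiconformal map $g$ satisfies
\begin{equation}\label{qcLp}
\|Dg-I\|_s\le C_K\|\mu_g\|_s,\qquad 2\le s\le 2q .
\end{equation}
Moreover $|Dg|^2\le C_KJ_g$, the inverse of $g$ is principal and $K$-quasiconformal, and composition with $g$ preserves $H^1_{\rm loc}$ and obeys the chain rule and the change of variables formula.
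\end{proposition}

\section{Weighted interior estimate}\label{s:int}

The main work of the paper is the following estimate. No sign condition is placed on $b$.

\begin{theorem}\label{thm:int}
Fix $K\ge1$ and $R>0$. Let $\alpha,b:\R^2\to\R$ satisfy
\[
K^{-1}\le\alpha\le K,\qquad |b|\le K,\qquad \Var\alpha+\Var b\le K .
\]
There is $C$, depending only on $K$ and $R$, such that for $\lambda\ge1$ every weak solution $u\in H^1(B(2R))$ of $\dv(\alpha\nabla u)+\lambda^2bu=0$ satisfies
\begin{equation}\label{int}
\sup_{B(R)}|u|\le e^{C\lambda}\sup_{B(2R)\setminus B(R)}|u| .
\end{equation}
\end{theorem}

Weak solutions are continuous by De Giorgi's theorem. By scaling we may take $R=4$. We may take $\lambda$ large, since increasing $\lambda$ with $\lambda^2b$ fixed preserves the hypotheses. By linearity it suffices to treat real $u$ with $|u|\le1$ on $B(8)\setminus B(4)$. Here and in the appendix, $C$ and the constants implied by $\lesssim$ and $O(\cdot)$ depend only on $K$, unless a subscript shows otherwise.

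The first step trades the discontinuities of $\alpha$ and $b$ for lower order terms.

\begin{lemma}\label{l:normal}
There is $p\in(2,4)$, depending only on $K$, with the following property for large $\lambda$. There are a homeomorphism $g$ of the plane with $|g(x)-x|\le1/4$, a real function $v\in W^{1,p}_{\rm loc}(B(7))$ with $|v|\lesssim|u\circ g^{-1}|\lesssim|v|$, real functions $V,P,\Lambda$ and a complex function $y$ on $\R^2$, such that $F=2\partial v-yv$ solves
\begin{equation}\label{system}
2\dbar F=-y\overline F-(\lambda^2V+P)v\qquad\text{in }B(7),
\end{equation}
and:
\begin{enumerate}
\item $V$ is smooth, and $\|V\|_\infty+\lambda^{-1}\|\nabla V\|_\infty+\|\nabla V\|_1\lesssim1$;
\item $\Lambda\ge\lambda$, the function $r=1/\Lambda$ is positive and $1$-Lipschitz, and $\int_{\Lambda>\lambda}\Lambda^p\lesssim\lambda^{p-1}$;
\item $|P|\le\Lambda^2$ and $\int P^2/\Lambda^2\lesssim\lambda$;
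\item $\|y\|_2^2\lesssim\lambda$, $\|y\|_p^p\lesssim\lambda^{p-1}$, and $\|y\|_{L^p(B(z,r(z)/4))}\lesssim r(z)^{2/p-1}$ for every $z$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{s:app}. One may think of $y$ and $P$ as concentrated on $O(\lambda)$ discs of radius $1/\lambda$, and of $r$ as a local wavelength.

We remove the term $y\overline F$ by the similarity principle of Bers and Vekua \cite{ve}, whose use for Landis type estimates goes back to \cite{ksw}. Put
\[
\omega=\omega_1+i\omega_2=-\tfrac12\,\mathcal C\big(\mathbf 1_{B(7)}\,y\overline F/F\big),
\]
where the quotient is zero when $F=0$. By Proposition \ref{p:cauchy}, $T=|y|+|\nabla\omega|$ satisfies $\|T\|_2^2\lesssim\lambda$ and $\|T\|_p^p\lesssim\lambda^{p-1}$, and $|\omega|\lesssim\lambda$. Since $F\in L^p_{\rm loc}$, equation \eqref{system} gives $F\in W^{1,p/2}_{\rm loc}$, so the product rule applies and
\begin{equation}\label{gauge}
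2\dbar(e^{-\omega}F)=-(\lambda^2V+P)e^{-\omega}v .
\end{equation}
The right side is locally bounded, so in fact $F\in W^{1,p}_{\rm loc}(B(7))$.

We gather the error terms into
\[
\E=T^2+P^2/\Lambda^2+|\nabla V|^2+\Lambda^2\mathbf 1_{\Lambda>\lambda},\qquad \Lambda_*=1+\log(\Lambda/\lambda).
\]
On $\{\Lambda>\lambda\}$, Young's inequality gives $\Lambda_*^2\E\lesssim\lambda^{2-p}(T^p+\Lambda^p)$. Elsewhere $\Lambda_*=1$, and $\nabla\Lambda=0$ almost everywhere. Hence
\begin{equation}\label{errors}
\int\Lambda_*^2\,\E\lesssim\lambda,\qquad |\nabla\Lambda|/\Lambda\le\E^{1/2}.
\end{equation}

Next we claim that, for some $C_0\lesssim1$, the H\"older continuous function
\begin{equation}\label{W0}
W_0=e^{-2\omega_1}(|F|^2+\Lambda^2v^2)\quad\text{satisfies}\quad W_0(z)\le e^{2C_0\lambda},\qquad 5\le|z|\le6 .
\end{equation}
Since $r$ is Lipschitz, (2) implies $\Lambda\lesssim\lambda^{(p-1)/(p-2)}$. On $B(z,1/2)$ we have $|v|\lesssim1$, so by \eqref{gauge} the function $e^{-\omega}F$ is holomorphic there up to an error $O(e^{C\lambda})$. Its value at $z$ therefore equals its average against a radial test function centered at $z$, up to a similar error. Inserting $F=2\partial v-yv$ and integrating by parts shows that this average is $O(e^{C\lambda})$, which proves \eqref{W0}.

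We now construct the weight. Fix a smooth nondecreasing $\psi$ with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[2,\infty)$. Let $M$ be a large parameter, on which implied constants do not depend. Choose a smooth function $s\mapsto\tilde s$ which is constant near $0$, has derivative in $[0,1]$, satisfies $\tilde s\ge\max(s,M\lambda/2)$, and equals $s$ for $s\ge M\lambda$. Set
\[
a(x,s)=\big(1+\lambda^2V(x)/\tilde s^2\big)^{1/2},
\]
so that
\begin{equation}\label{abounds}
|a-1|+|s\,\partial_sa|\lesssim\lambda^2/\tilde s^2\lesssim M^{-2},\qquad |\nabla_xa|\lesssim\lambda^2|\nabla V|/\tilde s^2 .
\end{equation}
With $\Omega=B(6)$, $\varphi_0=-C_0\lambda$ and a small $\ep>0$, we define $\varphi$ by
\begin{equation}\label{weight}
\dv\big(a(x,|\nabla\varphi|)\nabla\varphi\big)=\sigma\ \text{ in }\Omega,\qquad \varphi|_{\partial\Omega}=\varphi_0,\qquad
\sigma=\ep^{-2}\Lambda^2\psi(W),\qquad W=e^{2\varphi}W_0 .
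\end{equation}
The right side is bounded and nondecreasing in $\varphi$, so \eqref{weight} is the Euler--Lagrange equation of a convex coercive functional, and has a solution. The equation is uniformly elliptic by \eqref{abounds}. Standard regularity theory \cite[Chapters 3 and 4]{lu} shows that $\nabla\varphi$ is H\"older continuous on $\overline\Omega$, and then that $\varphi\in C^2(\overline\Omega)$. By the maximum principle $\varphi\le\varphi_0$, so
\begin{equation}\label{collar}
W\le1\quad\text{and}\quad\sigma=0,\qquad 5\le|z|\le6 .
\end{equation}
We use the notation
\[
G=|\nabla\varphi|,\qquad \ell=\log_+(G/\lambda),\qquad N=\int\sigma,\qquad S=\int\ell\,\sigma .
\]
Integrals involving $\varphi$ are over $\Omega$, and $a$ stands for $a(x,G(x))$ unless its arguments are shown.

The function $W$ plays the role of the weighted pointwise energy in \cite{ds}, and \eqref{weight} penalizes it for exceeding one. Since $W$ turns out to be bounded, the task is to bound the oscillation of $\varphi$ by $C\lambda$. We do this by estimating $S$ from both sides. A geometric argument shows that a large oscillation forces $G/\lambda$ to be large on average with respect to $\sigma$. A Carleman type identity shows that $\sigma$ has little mass where $G/\lambda$ is large.

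Choosing a Carleman weight according to the solution is an idea of Wolff \cite{wo}. The operator in \eqref{weight} is that of the complex eikonal equation \cite{mt}. The use of Gauss--Bonnet on level sets is in the spirit of \cite{st}.

\begin{lemma}\label{l:W}
We can fix $\ep$, depending only on $K$, so that $W\le9$ on $\Omega$.
\end{lemma}

\begin{proof}
In this proof constants do not depend on $\ep$. Suppose that $\sqrt W$ attains a maximum $m>3$ at $z_0$. By \eqref{collar}, $|z_0|<5$. Put $\Lambda_0=\Lambda(z_0)$, $\rho=\ep/\Lambda_0$ and $B=B(z_0,\rho)$. On $B$ we have $\Lambda=\Lambda_0(1+O(\ep))$.

Let $\varphi_1,\varphi_2$ vanish on $\partial B$ and solve $\Delta\varphi_1=\sigma$ and $\Delta\varphi_2=-\dv((a-1)\nabla\varphi)$. Since $0\le\sigma\lesssim\rho^{-2}$ and $|a-1|G\lesssim\lambda$, the Green function representation gives
\[
-C\le\varphi_1\le0,\qquad|\nabla\varphi_1|\lesssim\rho^{-1},\qquad|\varphi_2|\lesssim\rho\lambda\le\ep .
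\]
The harmonic function $\varphi-\varphi_1-\varphi_2$ has $C^2$ boundary values. It is therefore the real part of a holomorphic function $\Phi$ which is continuous on $\overline B$. The $\C^2$-valued function $\Xi=e^{\Phi-\omega}(F,\Lambda_0v)$ satisfies
\begin{equation}\label{Xi}
|\Xi|=\sqrt W\,e^{-\varphi_1}(1+O(\ep))\lesssim m .
\end{equation}
From \eqref{gauge}, $2\dbar v=\overline F+\bar yv$ and $|2\dbar\omega|\le|y|$, we get $|\dbar\Xi|\lesssim(\Lambda_0+|y|)m$. By (4) and Proposition \ref{p:cauchy}, $\Xi=\Xi_0+O(\ep^\gamma m)$ with $\Xi_0$ holomorphic and $\gamma=1-2/p$.

By \eqref{Xi}, $|\Xi_0|\le(1+C\ep^\gamma)m$ on $\partial B$, and hence in $B$. Evaluating \eqref{Xi} at $z_0$ gives $-\varphi_1(z_0)\lesssim\ep^\gamma$. On the other hand, the Cauchy estimate for $\Xi_0$ and the bound on $\nabla\varphi_1$ give
\[
\sqrt{W(z)}\ge m\big(1-C\ep^\gamma-C|z-z_0|/\rho\big),\qquad|z-z_0|\le\rho/2 .
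\]
So for small $\ep$ we have $W\ge2$ and $\sigma\gtrsim\rho^{-2}$ on a disc $B(z_0,c\rho)$, with $c>0$ independent of $\ep$. This forces $-\varphi_1(z_0)\gtrsim1$, a contradiction when $\ep$ is small.
\end{proof}

From now on $\ep$ is fixed, so that $\sigma\lesssim\Lambda^2$. Where $G>0$ we write $\nu=\nabla\varphi/G$ and $\tau=\nu^\perp$.

\begin{lemma}\label{l:GB}
For every $L\ge1$,
\begin{equation}\label{GB}
2\pi(\varphi_0-\min\varphi)+LN\le S+CN+C_L\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Define
\[
f(x,s)=\log\frac s\lambda-\int_s^\infty\Big(\frac{\partial_t(ta(x,t))}{a(x,t)^2}-1\Big)\frac{dt}t,\qquad\text{so that}\qquad \partial_sf=\frac{\partial_s(sa)}{sa^2}.
\]
The expression in parentheses is $O(\lambda^2/\tilde t^2)$, and its $x$-gradient is $O(\lambda^2|\nabla V|/\tilde t^2)$. The integral is thus $O(M^{-2}(1+\log_+(M\lambda/s)))$, and for large $M$,
\begin{equation}\label{fbounds}
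f\le\log_+(s/\lambda)+C,\qquad s|\nabla_xf|\lesssim\lambda|\nabla V|,\qquad (f-L)\,s\,a(x,s)\ge-C_L\lambda .
\end{equation}

Where $G>0$, let $\kappa=\dv\nu$ be the curvature of the level curves. Then \eqref{weight} reads
\[
\sigma=\partial_s(sa)\,\partial_\nu G+aG\kappa+\nabla_xa\cdot\nabla\varphi .
\]
Using this to eliminate $\partial_\nu G$, we find
\[
\dv\big(f(x,G)\,a\nabla\varphi\big)=(f+a^{-1})\sigma-G\kappa+O(\lambda|\nabla V|).
\]
To handle the critical points, replace $f(x,G)$ by $f(x,\max(G,\delta))$ with $\delta>0$. The same formula holds, except that $a^{-1}\sigma-G\kappa$ is multiplied by $\mathbf 1_{G>\delta}$. Apply the divergence theorem and the upper bound for $f$, and let $\delta\to0$. Since $|G\kappa|\le|D^2\varphi|$, we obtain
\[
\int_{\partial\Omega}faG+\int_{G>0}G\kappa\le S+CN+C\lambda .
\]
Here we used that the outward normal derivative of $\varphi$ on $\partial\Omega$ equals $G$. For the same reason $\int_{\partial\Omega}aG=N$, so the first term is at least $LN-C_L\lambda$ by \eqref{fbounds}.

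By Sard's theorem, almost every $t\in(\min\varphi,\varphi_0)$ is a regular value. For such $t$, the set $\{\varphi=t\}$ is a nonempty finite union of $C^2$ Jordan curves in $\Omega$. Since $\sigma\ge0$, the maximum principle gives $\varphi\le t$ inside each curve. Thus $\nu$ is its outward normal, and the integral of $\kappa$ over it is $2\pi$. By the coarea formula, $\int_{G>0}G\kappa\ge2\pi(\varphi_0-\min\varphi)$.
\end{proof}

The upper bound for $S$ requires control of the Hessian. Put
\[
\psi_1=\psi\Big(\frac{G}{M\Lambda}\Big),\qquad\psi_2=\psi\Big(\frac{2G}{M\Lambda}\Big),\qquad \mathcal I=\int\psi_2^2\,\ell\,\frac{|D^2\varphi|^2}{G^2}.
\]
Note that $\psi_2=1$ where $G\ge M\Lambda$, and that $\ell\ge1$ where $\psi_2\ne0$.

\begin{lemma}\label{l:hess}
For large $M$ we have $\mathcal I\le CM^{-2}S+C_M\lambda$.
\end{lemma}

\begin{proof}
By \eqref{abounds} and \eqref{weight}, $|\Delta\varphi|\lesssim\sigma+M^{-2}|D^2\varphi|+\lambda|\nabla V|$. Together with $|D^2\varphi|^2=(\Delta\varphi)^2-2\det D^2\varphi$, this gives
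\[
|D^2\varphi|^2\le C\sigma^2+C\lambda^2|\nabla V|^2-3\det D^2\varphi .
\]
Where $\psi_2\neq0$ we have $\sigma\lesssim M^{-2}G^2$ and $\ell\lambda^2\lesssim G^2$. Therefore
\begin{equation}\label{hess1}
\mathcal I\le CM^{-2}S+C\lambda-3\int\psi_2^2\,\ell\,G^{-2}\det D^2\varphi .
\end{equation}

Let $\theta$ be the argument of $\nabla\varphi$. On $\{G>0\}$ the field $\nabla\theta$ is well defined and curl free, with $|\nabla\theta|\le|D^2\varphi|/G$ and $G\,\nabla G\wedge\nabla\theta=\det D^2\varphi$. The function
\[
\Psi(x,s)=\int_0^s\psi\Big(\frac{2t}{M\Lambda(x)}\Big)^2\log\frac t\lambda\,\frac{dt}t
\]
is nonnegative, vanishes for small $s$, and satisfies
\[
\curl\big(\Psi(x,G)\nabla\theta\big)=\psi_2^2\,\ell\,G^{-2}\det D^2\varphi+\nabla_x\Psi\wedge\nabla\theta .
\]
On $\partial\Omega$, wherever $G>0$, $\theta$ is the polar angle. By Stokes' theorem the left side has nonnegative integral. Differentiating under the integral sign, and using that $\psi'\ge0$ is supported in $[1,2]$, we get
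\[
|\nabla_x\Psi(x,G)|\le\psi_2^2\log(M\Lambda/\lambda)|\nabla\Lambda|/\Lambda .
\]
By \eqref{errors} and the Cauchy--Schwarz inequality, the last term of \eqref{hess1}, with its sign, is at most $C_M\lambda^{1/2}\mathcal I^{1/2}$. The lemma follows.
\end{proof}

\begin{lemma}\label{l:carl}
For large $M$ we have $S\le C_M(N+\lambda)$.
\end{lemma}

\begin{proof}
We work on the set $\{G\ge M\Lambda\}$, where $\lambda^2V=(a^2-1)G^2$. Take $\eta\in C_0^\infty(\Omega;[0,1])$ equal to one on $B(5)$, and put
\[
\zeta=\eta\,\psi_1\sqrt\ell,\qquad E=\frac{|D^2\varphi|}G+\frac\Lambda G\,\E^{1/2}.
\]
We first show that
\begin{equation}\label{zeta}
\int|\nabla\zeta|^2+\zeta^2E^2\le C\mathcal I+C_M\lambda .
\end{equation}
The terms containing $D^2\varphi$ are bounded by $C\mathcal I$. The term containing $\nabla\Lambda$ is supported where $G\le2M\Lambda$, and $\ell\le C_M\Lambda_*$ there. Also $\ell\Lambda^2/G^2\lesssim\Lambda_*$ when $G\ge\Lambda$. So these terms are covered by \eqref{errors}. The term containing $\nabla\eta$ is at most $C\int\ell\lesssim\lambda^{-1}\|G\|_{L^2(\Omega)}$. Testing \eqref{weight} against $\varphi-\varphi_0$ and using the Sobolev inequality gives $\|G\|_{L^2(\Omega)}\lesssim\|\sigma\|_{L^{p/2}(\Omega)}\lesssim\lambda^2$. This proves \eqref{zeta}.

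Regard $\nu$ as a complex number of modulus one, so that $2\dbar=\nu(\partial_\nu+i\partial_\tau)$. Define real functions $X_1,X_2,U,d$ by
\[
X_1+iaX_2=e^{\varphi-\omega_1}F\nu,\qquad U=e^{\varphi-\omega_1}v,\qquad d=U+X_1/G,
\]
and put $Z=X_1+iX_2$. Then $W=X_1^2+a^2X_2^2+\Lambda^2U^2$, and Lemma \ref{l:W} gives
\begin{equation}\label{Zd}
|Z|+\Lambda|d|\lesssim1,\qquad W\lesssim|Z|^2+\Lambda^2d^2 .
\end{equation}
The field $A=aG\tau=a(\nabla\varphi)^\perp$ has $\curl A=\sigma$. Write $\Gamma=(\nabla+iA-i\nabla\omega_2)Z=\Gamma_1+i\Gamma_2$, that is,
\[
\Gamma_1=\nabla X_1-(A-\nabla\omega_2)X_2,\qquad\Gamma_2=\nabla X_2+(A-\nabla\omega_2)X_1 .
\]
Direct calculation gives the Bochner type identity
\begin{equation}\label{bochner}
\curl(X_1\Gamma_2-X_2\Gamma_1)=\sigma|Z|^2+2\,\Gamma_1\wedge\Gamma_2 .
\end{equation}
Since $X_1,X_2,\omega_2$ are bounded and locally in $H^1$, mollification shows that it holds in the sense of distributions.

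To estimate the wedge product, write $X_1+iaX_2=e^{\varphi+i\omega_2}\nu\cdot e^{-\omega}F$ and apply \eqref{gauge}. With $\mathsf D=\partial_\nu+i\partial_\tau$,
\[
\big(\mathsf D-i(\mathsf D\omega_2)\big)(X_1+iaX_2)=G(X_1+iaX_2)-(\lambda^2V+P)U+O(|D^2\varphi|/G).
\]
Substituting $U=d-X_1/G$ and $\lambda^2V=(a^2-1)G^2$, the right side becomes
\[
G(a^2X_1+iaX_2)+O(\Lambda^2|d|+E).
\]
By the definition of $\Gamma$, the left side equals
\[
(\Gamma_1\cdot\nu-a\,\Gamma_2\cdot\tau)+i(\Gamma_1\cdot\tau+a\,\Gamma_2\cdot\nu)+G(a^2X_1+iaX_2)+O\big(|\nabla a|+|a-1|T\big).
\]
Here $\nabla a$ is the full gradient of $a(x,G(x))$, and the error is $O(E)$ by \eqref{abounds}. The terms with the large factor $G$ cancel; this is the reason for our choice of $a$. We are left with
\[
|\Gamma_1\cdot\nu-a\,\Gamma_2\cdot\tau|+|\Gamma_1\cdot\tau+a\,\Gamma_2\cdot\nu|\lesssim\Lambda^2|d|+E .
\]
It follows that $\Gamma_1\wedge\Gamma_2\ge c|\Gamma|^2-C(\Lambda^4d^2+E^2)$ for some $c>0$. Testing \eqref{bochner} against $\zeta^2$ and using \eqref{Zd}, we obtain
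\begin{equation}\label{carl1}
\int\zeta^2\big(\sigma|Z|^2+|\Gamma|^2\big)\lesssim\int|\nabla\zeta|^2+\zeta^2E^2+\zeta^2\Lambda^4d^2 .
\end{equation}

It remains to estimate $d$. Since $\partial_\nu v=\real(F\nu)+v\real(y\nu)$, we have $\partial_\nu U=Gd+O(T|U|)$. Also $\partial_\nu X_1=O(|\Gamma|+T)$, because $A\cdot\nu=0$. Hence
\[
Gd=\partial_\nu d+O\big(T|d|+G^{-1}(|\Gamma|+T+|D^2\varphi|/G)\big).
\]
Multiply by $\zeta^2\Lambda^4d/G$, and integrate the term containing $\partial_\nu(d^2)$ by parts. This produces $-\frac12\int d^2\dv(\zeta^2\Lambda^4\nu/G)$. Using $\Lambda|d|\lesssim1$, $\Lambda/G\le M^{-1}$ and \eqref{errors}, we get
\[
\int\zeta^2\Lambda^4d^2\lesssim\int\zeta\Lambda^2|d|\,\big(|\nabla\zeta|+\zeta E+M^{-2}\zeta|\Gamma|\big).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{carl2}
\int\zeta^2\Lambda^4d^2\lesssim\int|\nabla\zeta|^2+\zeta^2E^2+M^{-4}\zeta^2|\Gamma|^2 .
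\end{equation}

Where $\sigma>0$ we have $W>1$. So \eqref{Zd} and $\sigma\lesssim\Lambda^2$ give $\sigma\lesssim\sigma|Z|^2+\Lambda^4d^2$. For large $M$, combining \eqref{zeta}, \eqref{carl1}, \eqref{carl2} and Lemma \ref{l:hess} yields
\[
\int\zeta^2\sigma\le CM^{-2}S+C_M\lambda .
\]
On the support of $\sigma$ we have $\eta=1$, and hence $\ell\le\zeta^2+\log(2M)+\log(\Lambda/\lambda)$. By \eqref{errors}, $\int\sigma\log(\Lambda/\lambda)\lesssim\lambda$. Thus $S\le CM^{-2}S+N\log(2M)+C_M\lambda$, and we absorb the first term on the right.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Fix $M$, depending only on $K$, so that the preceding lemmas hold. Insert Lemma \ref{l:carl} into \eqref{GB}, and take $L$ large enough to absorb the multiples of $N$. This gives $\varphi_0-\min\varphi\lesssim\lambda$. By Lemma \ref{l:W}, $\Lambda|v|\le3e^{\omega_1-\varphi}\le e^{C\lambda}$ on $\Omega$. Since $g(B(4))\subseteq\Omega$, we conclude that $|u|\le e^{C\lambda}$ on $B(4)$.
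\end{proof}

\section{High frequency bound on the cutoff resolvent}\label{s:res}

We prove Theorems \ref{thm:res} and \ref{thm:sc} together. In this section $H$ denotes the more general operator $\beta^{-1}(-\dv\alpha\nabla+Q)$, where $Q$ is real, supported in $\overline{B(R_0)}$, and satisfies
\begin{equation}\label{Q}
\|Q\|_\infty+\Var Q\le K\lambda_0^2
\end{equation}
for a fixed $K$. We estimate the resolvent near $\lambda=\lambda_0$, with constants independent of $\lambda_0$ and $Q$. Enlarging $\chi$, we may assume that it is real and equal to one near $\overline{B(R_0)}$. Fix $R\ge1$ with $\supp\chi\subseteq B(R)$.

Let $\Hk_j$ be the Hankel function of the first kind. If $k>0$ and $\supp f\subseteq B(R)$, an outgoing solution of $(H-k^2)u=f$ has the form
\begin{equation}\label{outgoing}
u=\sum_{j\in\mathbb Z}c_j\Hk_j(k|x|)e^{ij\theta},\qquad|x|\ge R,
\end{equation}
where $\theta$ is the polar angle. Green's formula and the Wronskian identity give
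\begin{equation}\label{flux}
\imag\int u\bar f\beta\,dx=4\sum_j|c_j|^2 .
\end{equation}
A pole of $R_\chi$ at $k>0$ would give a nonzero outgoing solution with $f=0$. By \eqref{flux} it has compact support, which contradicts Theorem \ref{thm:int}. So there are no poles on $(0,\infty)$. We will also use that $|\Hk_j|$ is decreasing on $(0,\infty)$, a consequence of Nicholson's formula \cite[Sections 13.73 and 13.74]{wa}.

\begin{lemma}\label{l:density}
If $\lambda_0\ge2$, $|k-\lambda_0|\le1$, and $f$ is real and supported in $B(R)$, then
\[
\imag\int(R(k)f)f\beta\,dx\le e^{Ck}\|f\|_{\mathcal H}^2 .
\]
\end{lemma}

\begin{proof}
Let $\|f\|_{\mathcal H}=1$ and $u=R(k)f$, and put $c=(\sum|c_j|^2)^{1/2}$. The function $\Phi=\imag u$ solves the homogeneous equation, to which Theorem \ref{thm:int} applies with $\lambda=k$ and $b=\beta-Q/k^2$. Let $m=\sup_{B(3R)}|\Phi|$.

For $|x|\ge R$, the $j$th Fourier coefficient of $\Phi$ is $A_j\Hk_j(k|x|)+B_jJ_j(k|x|)$, where $|A_j|+|B_j|\le C(|c_j|+|c_{-j}|)$ and the Bessel function satisfies $|J_j|\le1$. Let $L\ge14R$. For $|j|\le Lk$ and $|x|\ge R$, the recurrence $\Hk_{j+1}(z)=(2j/z)\Hk_j(z)-\Hk_{j-1}(z)$ gives $|\Hk_j(k|x|)|\le e^{C_Lk}$.

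For $|j|>Lk$, the decreasing function $Y(s)=|\Hk_j(e^s)|$ satisfies $Y''\ge(j^2-e^{2s})Y\ge j^2Y/4$ when $kR\le e^s\le7kR$. Comparison with a hyperbolic cosine gives
\[
|\Hk_j(k|x|)|\le2^{1-|j|/2}|\Hk_j(kR)|,\qquad2R\le|x|\le7R .
\]
Summing over $j$, the $L^2$ norm of $\Phi$ on this annulus is at most $e^{C_Lk}c+C2^{-Lk/2}m$. Interior elliptic estimates on the annulus, followed by Theorem \ref{thm:int} with radius $3R$, give
\[
m\le e^{Ck}\big(e^{C_Lk}c+2^{-Lk/2}m\big),
\]
with $C$ independent of $L$. Fixing $L$ large yields $m\le e^{Ck}c$. By \eqref{flux}, $c^2\le Cm$. Hence $c\le e^{Ck}$, and \eqref{flux} completes the proof.
\end{proof}

To leave the real axis we use Vodev's identity \cite{vo14}. Let $R^0(\lambda)$ be the free resolvent. Take $\chi_1\in C_0^\infty(\R^2)$ equal to one near $\overline{B(R_0)}$, with $\chi=1$ near $\supp\chi_1$. In the first quadrant,
\[
(1-\chi_1)R(\mu)=R^0(\mu)\big(1-\chi_1+[\Delta,\chi_1]R(\mu)\big),\qquad
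R(\lambda)(1-\chi_1)=\big(1-\chi_1-R(\lambda)[\Delta,\chi_1]\big)R^0(\lambda).
\]
Insert $1=\chi_1(2-\chi_1)+(1-\chi_1)^2$ between the two resolvents in $R(\lambda)-R(\mu)=(\lambda^2-\mu^2)R(\lambda)R(\mu)$. This gives
\begin{align*}
R_\chi(\lambda)-R_\chi(\mu)={}&(\lambda^2-\mu^2)R_\chi(\lambda)\chi_1(2-\chi_1)R_\chi(\mu)\\
&+\big(1-\chi_1-R_\chi(\lambda)[\Delta,\chi_1]\big)\,\chi\big(R^0(\lambda)-R^0(\mu)\big)\chi\,\big(1-\chi_1+[\Delta,\chi_1]R_\chi(\mu)\big),
\end{align*}
and the identity persists under meromorphic continuation.

Interior elliptic estimates give $\|[\Delta,\chi_1]R_\chi(\mu)\|\le C(1+|\mu|)(1+\|R_\chi(\mu)\|)$. The same bound holds with the factors reversed, by transposition. The kernel $\frac i4\Hk_0(\lambda|x-y|)$ of $R^0$ shows that $\|\partial_\lambda\chi R^0(\lambda)\chi\|\le C(1+|\lambda|^{-1})$ for $\real\lambda>0$ and $|\imag\lambda|\le1$. Therefore, if $\lambda_0>0$ and $\lambda,\mu$ are not poles and lie within $\min(1,\lambda_0/2)$ of $\lambda_0$,
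\begin{equation}\label{vodev}
\|R_\chi(\lambda)-R_\chi(\mu)\|\le C(\lambda_0^2+\lambda_0^{-1})|\lambda-\mu|\big(1+\|R_\chi(\lambda)\|\big)\big(1+\|R_\chi(\mu)\|\big).
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:res} and \ref{thm:sc}]
Let $\lambda_0\ge2$, and let $f$ be real and supported in $B(R)$. By Stone's formula and Lemma \ref{l:density}, the spectral measure of $f$ has density at most $e^{C\lambda_0}\|f\|^2_{\mathcal H}$ on $[(\lambda_0-1)^2,(\lambda_0+1)^2]$. For $\mu=\lambda_0+i\delta$ with $0<\delta\le1$, the spectral theorem then gives
\[
\|R_\chi(\mu)\|\le e^{C_1\lambda_0}\delta^{-1/2}.
\]
Take $\delta=e^{-C_2\lambda_0}$ with $C_2$ large. If $|\lambda-\lambda_0|\le\delta$, the coefficient of $1+\|R_\chi(\lambda)\|$ in \eqref{vodev} is at most $1/2$. Thus $\|R_\chi(\lambda)\|\le2\|R_\chi(\mu)\|+1\le e^{C\lambda_0}$ at every point of this disc that is not a pole. This uniform bound rules out poles in the disc.

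Taking $Q=0$ proves Theorem \ref{thm:res} for $\real\lambda\ge2$. The range $1\le\real\lambda\le2$ follows by compactness, since there are no real poles. For Theorem \ref{thm:sc}, enlarge $R_0$ so that $\supp V\subseteq B(R_0)$, and take $\beta=1$, $Q=h^{-2}V$ and $\lambda_0=\sqrt E/h$.
\end{proof}

\section{Wave decay}\label{s:decay}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We return to $Q=0$. Take a real $\chi\in C_0^\infty(\R^2)$ equal to one near the closed disc of radius $\max(R,R_0,R_1)$, and let $B=B(R')$ contain its support.

We first bound the resolvent for small $k>0$. Let $u=R(k)f$ with $\supp f\subseteq B$, and let $\langle u\rangle$ be the mean of $u$ on $\partial B$. Since each $|\Hk_j|$ is decreasing, every mode in \eqref{outgoing} contributes a nonnegative amount to $-\real\int_{\partial B}\bar u\,\partial_{|x|}u$. The zero mode contributes at least $c|\langle u\rangle|^2/|\log k|$, because $z\Hk_0'(z)/\Hk_0(z)\sim1/\log z$ as $z\to0$. Green's formula and the Poincar\'e inequality give
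\[
|\log k|^{-1}\|u\|_{L^2(B)}^2\le C\big(k^2\|u\|_{L^2(B)}^2+\|f\|_2\|u\|_{L^2(B)}\big).
\]
Hence $\|R_\chi(k)\|\le C|\log k|$ for small $k$. Combining this with Theorem \ref{thm:res}, the absence of real poles, and \eqref{vodev}, we have
\begin{equation}\label{allk}
\|R_\chi(k)\|\le Ck^{-1/4}e^{Ck},\qquad\|\partial_kR_\chi(k)\|\le Ck^{-3/2}e^{Ck},\qquad k>0 .
\end{equation}

Zero is not an eigenvalue of $H$. So for bounded compactly supported $m$, Stone's formula reads
\[
\chi\,m(H^{1/2})\chi=\frac1{\pi i}\int_0^\infty m(k)\,k\,\big(R_\chi(k)-R_\chi(k)^*\big)\,dk .
\]
For large $t$ put $k_0=c\log t$, with $c>0$ small. Let $m(k)$ be $1-\psi(k/k_0)$ times one of the functions
\[
\cos(tk),\qquad k^2\cos(tk),\qquad k^{-1}\sin(tk),\qquad k\sin(tk),
\]
with $\psi$ as in Section \ref{s:int}. By \eqref{allk}, the integral over $k\le1/t$ is $O(t^{-3/4})$. One integration by parts shows that the rest is $O(t^{-1/2}e^{Ck_0})$. For small $c$, the whole is $O(t^{-1/4})$.

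Let $w^\sharp=\psi(H^{1/2}/k_0)w$ and $w^\flat=w-w^\sharp$. Since $w_0=\chi w_0$ and $w_1=\chi w_1$, formula \eqref{soln} gives
\[
\|\chi w^\flat(t)\|_2+\|\chi\partial_tw^\flat(t)\|_2+\|\chi Hw^\flat(t)\|_2\le Ct^{-1/4}(\|w_0\|_2+\|w_1\|_2).
\]
By the Caccioppoli inequality, the same bound holds for $\|w^\flat(t)\|_{H^1(B(R_1))}$. For the remaining part, the spectral theorem gives
\[
\|w^\sharp(t)\|_{H^1(\R^2)}+\|\partial_tw^\sharp(t)\|_2\le Ck_0^{-s}\big(\|(1+H)^{\frac{s+1}2}w_0\|_{\mathcal H}+\|(1+H)^{\frac s2}w_1\|_{\mathcal H}\big).
\]
This proves \eqref{decay} for large $t$. For bounded $t$ it follows directly from \eqref{soln}.
\end{proof}

We close with the standard whispering gallery example, which shows that \eqref{decay} and \eqref{res} are optimal. Let $\alpha\equiv1$, and let $\beta=16$ on $B(1)$ and $\beta=1$ elsewhere. Let $\lambda_j^2$ be the lowest Dirichlet eigenvalue of $H$ on $B(2)$ among functions with angular dependence $\cos j\theta$. Rayleigh quotients give $j^2/64\le\lambda_j^2\le(1+o(1))j^2/16$.

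For large $j$ we thus have $j^2/|x|^2-\lambda_j^2\ge j^2/8$ on $1<|x|<2$, so the normalized eigenfunction is exponentially small on $3/2<|x|<2$. Cutting it off gives $v_j$, supported in $B(2)$, with $\|v_j\|_{\mathcal H}=1$ and $(H-\lambda_j^2)v_j=O(e^{-cj})$ in every $\mathcal D(H^n)$. Hence $\|R_\chi(\lambda_j)\|\gtrsim e^{cj}$ if $\chi=1$ on $B(2)$. For the data $(v_j,0)$ and $R_1=2$, the left side of \eqref{decay} remains comparable to $j$ up to time $e^{cj/2}$, while the numerator on the right is comparable to $j^{s+1}$.

\appendix
\section{Reduction to a first order system}\label{s:app}

Here we prove Lemma \ref{l:normal}. We first divide $u$ by a positive function which brings the leading coefficient close to one in $L^2$. We then remove this coefficient by a quasiconformal map depending on the solution, a device also used in \cite{lmnn}. This leaves a potential which is only slightly better than integrable. We regularize it at its critical radius, in the sense of Fefferman and Phong \cite{fe}.

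\begin{proof}[Proof of Lemma \ref{l:normal}]
\emph{Step 1.} The functions $\gamma=\alpha^{-1/2}$ and $n=b/\alpha$ are bounded and have variation $O(1)$. Let $D=B(8)$, and let $m_1$ minimize
\[
\int_D\alpha|\nabla m|^2+\lambda^2(m-\gamma)^2\qquad\text{over }m\in\gamma_\lambda+H^1_0(D).
\]
Then $\dv(\alpha\nabla m_1)=\lambda^2(m_1-\gamma)$, and truncation shows that $K^{-1/2}\le m_1\le K^{1/2}$. Comparing with $m=\gamma_\lambda$ and using \eqref{moll} gives $\|m_1-\gamma\|^2_{L^2(D)}\lesssim\lambda^{-1}$.

The quotient $u_1=u/m_1$ lies in $H^1_{\rm loc}\cap L^\infty_{\rm loc}$. Taking the divergence of $\alpha(m_1\nabla u-u\nabla m_1)$, we find
\[
\dv(\alpha_1\nabla u_1)+\lambda^2b_1u_1=0\ \text{ in }D,\qquad\alpha_1=\alpha m_1^2,\qquad b_1=bm_1^2+m_1(m_1-\gamma).
\]
Set $\alpha_1=1$ and $b_1=n$ outside $D$. Then $K^{-2}\le\alpha_1\le K^2$, $|b_1|\lesssim1$, and
\begin{equation}\label{a1}
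\|\alpha_1-1\|_2^2+\|b_1-n_\lambda\|_2^2\lesssim\lambda^{-1}.
\end{equation}

\emph{Step 2.} Let $e=\nabla u_1/|\nabla u_1|$ where this is defined, and $e=(1,0)$ elsewhere. The matrix
\[
\mathsf A=\alpha_1\,e\otimes e+\alpha_1^{-1}e^\perp\otimes e^\perp
\]
has determinant one and satisfies $\mathsf A\nabla u_1=\alpha_1\nabla u_1$. This is where we use that $u$ is real. Let $g$ and $q$ be given by Proposition \ref{p:qc}, and put $f=g^{-1}$.

By \eqref{a1} and \eqref{qcLp}, $\|Dg-I\|_2^2+\|Dg-I\|_{2q}^{2q}\lesssim\lambda^{-1}$. Proposition \ref{p:cauchy} then gives $|g(x)-x|\le1/4$ for large $\lambda$. Changing variables,
\[
\|Df-I\|_2^2=\int|(Dg)^{-1}(I-Dg)|^2J_g\lesssim\lambda^{-1}.
\]
Since $|\mu_f|\lesssim\min(1,|Df-I|)$, applying \eqref{qcLp} to $f$ gives $\|Df-I\|_{2q}^{2q}\lesssim\lambda^{-1}$ as well. The function $v=u_1\circ f$ solves
\[
\Delta v+\lambda^2(b_1\circ f)J_f\,v=0\qquad\text{in }g(D)\supseteq B(7).
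\]

Put $V=(n_\lambda\circ f)_\lambda$. By \eqref{moll} and a change of variables, $\|\nabla(n_\lambda\circ f)\|_2^2\lesssim\lambda$, and hence $\|V-n_\lambda\circ f\|_2^2\lesssim\lambda^{-1}$. Moreover
\[
\|\nabla(n_\lambda\circ f)\|_1\lesssim\int|\nabla n_\lambda|J_g^{1/2}\lesssim\|\nabla n_\lambda\|_1+\|\nabla n_\lambda\|_2\|Dg-I\|_2\lesssim1 .
\]
This proves (1). Now $\Delta v+(\lambda^2V+P_1)v=0$ in $B(7)$, where $P_1=\lambda^2\big((b_1\circ f)J_f-V\big)\mathbf 1_{B(7)}$. We decompose
\[
(b_1\circ f)J_f-V=\big((b_1-n_\lambda)\circ f\big)J_f^{1/2}+(b_1\circ f)(J_f-J_f^{1/2})+(n_\lambda\circ f)(J_f^{1/2}-1)+(n_\lambda\circ f-V).
\]
The first and last terms have squared $L^2$ norm $O(\lambda^{-1})$. The other two are $O(|Df-I|+|Df-I|^2)$. Therefore
\begin{equation}\label{P1}
\int\min\big(|\lambda^{-2}P_1|^2,\,|\lambda^{-2}P_1|^q\big)\lesssim\lambda^{-1}.
\end{equation}
Fix $p\in(2,2q)$. Then $v\in W^{2,q}_{\rm loc}\subseteq W^{1,p}_{\rm loc}$.

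\emph{Step 3.} For a small absolute constant $\delta>0$, chosen in Step 4, define
\[
r(z)=\sup\Big\{\rho\le\lambda^{-1}:\ \rho^{2q-2}\int_{B(z,\rho)}|P_1|^q\le\delta^q\Big\},\qquad\Lambda=1/r .
\]
This function is bounded below because $P_1\in L^q$. It is $1$-Lipschitz because $B(z',\rho-|z-z'|)\subseteq B(z,\rho)$.

If $\Lambda(z)>t\ge\lambda$, the mean of $|P_1|^q$ over $B(z,r(z))$ equals $\pi^{-1}\delta^q\Lambda(z)^{2q}$. The Hardy--Littlewood maximal function of $|P_1|^q\mathbf 1_{|P_1|>\delta\lambda^2/4}$ is then at least $c\,\delta^qt^{2q}$ at $z$. By \eqref{P1} and the weak type inequality,
\[
|\{\Lambda>t\}|\le C_\delta\, t^{-2q}\lambda^{2q-1},\qquad t\ge\lambda .
\]
Since $p<2q$, integration in $t$ proves (2).

\emph{Step 4.} Let $\mathcal L=-\Delta+\Lambda^2$. The function $\xi=\mathcal L^{-1}|P_1|$ is nonnegative and continuous, and tends to zero at infinity. Let $z$ be a maximum point, and put $r=r(z)$ and $B=B(z,r/2)$. On $B$ we have $\Lambda\ge2/(3r)$. Let $\mathcal G_B$ be the Dirichlet Green operator of $-\Delta$ on $B$, and $I_0$ the modified Bessel function. The comparison principle gives
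\[
\xi\le\xi(z)\,\frac{I_0(2|\cdot-z|/(3r))}{I_0(1/3)}+\mathcal G_B|P_1|\qquad\text{on }B .
\]
Evaluating at $z$ gives $\xi(z)\lesssim r^{2-2/q}\|P_1\|_{L^q(B)}\le\delta$. We fix $\delta$, depending only on $K$, so that $\xi\le1/3$. The series $m_2=\sum_{j\ge0}(\mathcal L^{-1}P_1)^j1$ then converges uniformly, and $\eta=m_2-1$ satisfies
\begin{equation}\label{eta}
|\eta|\le1/2,\qquad-\Delta\eta+\Lambda^2\eta=P_1m_2 .
\end{equation}
Test this against $\eta$, and split the right side according to whether $|P_1|\le\lambda^2$. By Young's inequality and \eqref{P1},
\begin{equation}\label{etaenergy}
\int|\nabla\eta|^2+\Lambda^2\eta^2\lesssim\lambda^{-2}\int_{|P_1|\le\lambda^2}P_1^2+\int_{|P_1|>\lambda^2}|P_1|\lesssim\lambda .
\end{equation}

Define
\[
y=2\partial m_2/m_2,\qquad P=P_1+\Delta m_2/m_2=\Lambda^2\eta/m_2 .
\]
Since $2\dbar y=\Delta m_2/m_2-|y|^2$ and $2\dbar v=\overline F+\bar yv$, the equation for $v$ becomes \eqref{system}. Property (3) and the first bound in (4) follow from \eqref{eta} and \eqref{etaenergy}. On each disc $B(z,r(z)/2)$, \eqref{eta} bounds the $L^q$ norm of $\Delta\eta$ by $Cr(z)^{2/q-2}$. The interior $W^{2,q}$ estimate and the Sobolev inequality give the third bound in (4).

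For the second bound, put $s=p/2\in(1,q)$ and write $-\Delta\eta=f_1+f_2$, where
\[
f_1=P_1m_2\mathbf 1_{|P_1|\le\lambda^2}-\lambda^2\eta\mathbf 1_{\Lambda=\lambda},\qquad
f_2=P_1m_2\mathbf 1_{|P_1|>\lambda^2}-\Lambda^2\eta\mathbf 1_{\Lambda>\lambda}.
\]
By \eqref{P1}, \eqref{etaenergy} and (2), we have $\|f_1\|_2^2\lesssim\lambda^3$ and $\|f_2\|_s^s\lesssim\lambda^{p-1}$. The function $\eta$ belongs to $W^{2,q}(\R^2)$ and decays exponentially, so we may integrate by parts to get
\[
\int|\nabla\eta|^p\lesssim\int|\eta||\nabla\eta|^{p-2}|D^2\eta| .
\]
H\"older's inequality and the Calder\'on--Zygmund estimate then yield
\[
\|\nabla\eta\|_p^p\lesssim\int|\eta|^s|D^2\eta|^s\lesssim\|\eta\|_{2s/(2-s)}^s\|f_1\|_2^s+\|f_2\|_s^s\lesssim\lambda^{-(2-s)/2}\lambda^{3s/2}+\lambda^{p-1}=2\lambda^{p-1}.
\]
Here we used $|\eta|\le1/2$ and $\|\eta\|_2^2\lesssim\lambda^{-1}$. This completes the proof of (4).
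\end{proof}

\end{document}
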